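\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E\,}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\hR}{\widehat R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Quantum diffusion up to stretched exponential times}
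\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider the Schr\"odinger equation on $\R^d$, $d\ge2$, with a smooth Gaussian potential of strength $\eps$. Its averaged evolution was known to follow the linear Boltzmann equation up to times $\eps^{-2-\kappa}$ for a small $\kappa>0$. We prove that every $\kappa<\infty$ is allowed, and that for a Gevrey covariance the approximation lasts until time $\exp(\eps^{-c})$. The error is a power of $\eps$ in the Hilbert--Schmidt norm. This gives the heat equation as a scaling limit on all of these time scales, for every initial datum in $L^2$ and without averaging in time. The proof switches the potential on as a Brownian motion and follows a Riccati equation for products of two resolvents.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The weak coupling limit}
Our subject is the long-time behavior of solutions to
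\begin{equation}\label{schro}
i\partial_t\psi=H\psi,\qquad H=-\tfrac12\Delta+\eps V,
\end{equation}
on $\R^d$, $d\ge2$. Throughout, $V$ is a centered stationary Gaussian field with
\begin{equation}\label{cov}
\E V(x)V(0)=R(x)=\int e^{iq\cdot x}\hR(q)\dd q,\qquad R\in C_c^\infty(\R^d),\qquad \hR(0)>0 .
\end{equation}
Put $e(p)=|p|^2/2$ and $\mathrm d\mu_E(q)=\pi\delta(e(q)-E)\dd q$. A particle of unit momentum scatters at a rate of order $\eps^2$. If its collisions were independent, observables would evolve by the dual linear Boltzmann equation
\begin{equation}\label{boltz}
\partial_ta=p\cdot\nabla_xa+2\eps^2\int\hR(p-q)[a(x,q)-a(x,p)]\dd\mu_{e(p)}(q).
\end{equation}
For $t\gg\eps^{-2}$ this describes a diffusion on the length scale $\eps^{-1}t^{1/2}$. The quantum diffusion conjecture predicts that the diffusion continues forever if $d\ge3$, and up to a time exponential in $\eps^{-2}$ if $d=2$.

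The kinetic equation was derived for times of order $\eps^{-2}$ by Spohn \cite{Sp} and by Erd\H os and Yau \cite{EY}. Erd\H os, Salmhofer and Yau \cite{ESY1,ESY2} reached $t=\eps^{-2-\kappa}$ for $d\ge3$, with $\kappa$ up to $1/370$ when $d=3$. Hern\'andez \cite{He} found a different proof, which covers all $d\ge2$ and gives $\kappa$ of order $10^{-6}$ when $d=3$.

\subsection{Statement of the main result}
As in \cite{He}, we study the channel
\[
\cE_t[A]=\E e^{itH}Ae^{-itH}
\]
on Weyl quantizations $A=\Op(a)$. Write $a(x,p)=\int e^{ik\cdot x}\hat a(k,p)\dd k$ and
\[
n_a(k)=\|\nabla_p\hat a(k,\cdot)\|_{L^2}+(1+\eps^{-3/2}|k|)\,\|\hat a(k,\cdot)\|_{L^2}.
\]
For wavefunctions, $\hat\psi$ is the unitary Fourier transform. An \emph{annulus} is a set $\{r_1\le|p|\le r_2\}$ with $0<r_1<r_2<\infty$.

\begin{theorem}\label{main}
Let $d\ge2$. There is $c=c(d)>0$ with the following property. Assume \eqref{cov}, fix an annulus $\mathcal A$, and let $t_\eps$ be either
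\begin{enumerate}
\item[(i)] $t_\eps=\eps^{-2-\kappa}$, where $\kappa<\infty$ is arbitrary, or
\item[(ii)] $t_\eps=\exp(\eps^{-c\alpha})$, provided $\hR(q)\le Ce^{-|q|^\alpha}$ for some $\alpha\in(0,1)$.
\end{enumerate}
Let $\eps$ be sufficiently small in terms of these data. If $a_t$ solves \eqref{boltz} and $a_0$ is a Schwartz function supported in $\R^d\times\mathcal A$, then for $0\le t\le t_\eps$
\begin{equation}\label{mainHS}
\|\cE_t[\Op(a_0)]-\Op(a_t)\|_{HS}\le\eps^c\|n_{a_0}\|_{L^2}.
\end{equation}
Moreover there is a function $\phi\ge0$, depending on $\eps,t,a_0$, such that $\|\phi\|_{L^2}\le\eps^c\|n_{a_0}\|_{L^1}$ and, for every $\psi_0\in L^2(\R^d)$,
\begin{equation}\label{mainpsi}
\big|\E\br{\psi_t,\Op(a_0)\psi_t}-\br{\psi_0,\Op(a_t)\psi_0}\big|\le\int\phi(p)|\hat\psi_0(p)|^2\dd p .
\end{equation}
\end{theorem}

The norm $\|n_{a_0}\|_{L^1}$ is bounded for $a_0=a(x/\ell,p)$, uniformly in $\ell\ge\eps^{-3/2}$, so we may pass to the diffusive scaling. Write the collision term in \eqref{boltz} as $-2\eps^2\sC_Ea$ on the sphere $e(p)=E$, and let $\br{\cdot}_E$ be the average over this sphere. Let $g_E$ be the Gaussian density with characteristic function $\exp(-\br{(k\cdot p)\,(2\sC_E)^{-1}(k\cdot p)}_E)$.

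\begin{corollary}\label{heat}
Let $t=t(\eps)\le t_\eps$ satisfy $\eps^2t\to\infty$, and put $\ell=\eps^{-1}t^{1/2}$. For every $\psi_0\in L^2(\R^d)$ and $a\in C_c^\infty(\R^d\times(\R^d\setminus0))$,
\[
\lim_{\eps\to0}\E\br{\psi_t,\Op(a(x/\ell,p))\psi_t}=\iint\br{a(X,\cdot)}_{e(p)}\,g_{e(p)}(X)\,|\hat\psi_0(p)|^2\dd X\dd p .
\]
\end{corollary}

The main theorem of \cite{He} has an error $\eps^{2+\kappa}t$ with a fixed small $\kappa$. Ours stays small for all polynomial times, and in case (ii) for stretched exponential times. For $d=2$ this is the conjectured form of the time scale, with a smaller exponent. Within its range of times, however, \cite{He} is more general. It allows non-Gaussian potentials and all momenta $|p|\ge\eps^\theta$, and it bounds the operator norm. Estimate \eqref{mainpsi} gives an operator norm bound only after a set of initial momenta of measure $\eps^c$ is removed. We do not prove the full conjecture: our errors carry powers of $\log t$, which come from adding up scales and from excluding atypical regions by a union bound.

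\subsection{A heuristic sketch of the argument}
Pretend that space is a lattice and that $V$ is white noise. Let the variance $\tau$ of the potential grow from $0$ to $\eps^2$, and replace the missing variance by the damping it would cause. The resolvent $G$ then starts as a Fourier multiplier, ends as the true resolvent, and has norm about $1/\eta$, where $\eta$ is the remaining damping. By It\^o's formula, the matrix $T_{xy}=|G_{xy}|^2$ satisfies
\[
\mathrm dT=T^2\dd\tau+\text{errors}.
\]
Without errors, the solution is the sum $K$ of the ladder diagrams, which is a resolvent of \eqref{boltz}.

Two estimates reinforce each other. If $\eta\sum_y|G_{xy}|^4\le\delta^4$, a matrix martingale inequality bounds the errors by $\delta/\eta$ \emph{in operator norm}. Conversely, the quadratic variation of $G_{xy}$ is $(T^2)_{xy}$. If $\eta(T-K)$ has small norm, then $\eta T$ is a small operator plus a smoothing one, and for $d\ge2$ this improves the fourth moment bound. Only logarithms are lost.

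The difficulty is that the Riccati equation amplifies errors on slowly varying functions. The Ward identity lets us test such a function $f$ through the commutator $[G,f]$, which is correspondingly small. A correlated potential makes $T$ a superoperator, and a fixed time requires two different energies. We treat both by splitting each test matrix into a multiple of the Ward vector and a remainder which is not amplified. Kato smoothing then controls the integral over the energy difference.

\subsection{Related works}
For the Anderson model on $\Z^d$, Black, Drogin and Hern\'andez \cite{BDH} proved time-averaged diffusive bounds up to $t=\eps^{-2-\kappa}$, where $\kappa<2/13$ for $d=2$, $\kappa<2/9$ for $d=3$, and $\kappa<1/2$ in high dimension. They identify $\eps^{-4}$ as the limit of their approach. Fu \cite{Fu} extended it to block potentials. The use of $\ell^4$ norms of the resolvent to control recollisions comes from \cite{BDH}, and the equation for $|G_{xy}|^2$ goes back to \cite{EKYY}.

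Brownian flows along characteristics are a standard tool for random matrices \cite{vSW}. They led to delocalization and diffusion for band matrices \cite{DY,YY,D2,D3}, and to exponential lower bounds on the localization length of two-dimensional band matrices \cite{LY}. Those results rely on a large bandwidth.

The closest earlier method is in a preprint of OpenAI \cite{OAI}, which proposes a proof of absolutely continuous spectrum for the Anderson model on $\Z^d$, $d\ge3$. It also trades damping for randomness. It propagates the entrywise square of the resolvent, the fourth moments of its rows, and a Laplacian given by the Ward identity, with a norm like \eqref{norm}. Our bootstrap controls the analogues of these three quantities. That preprint works at a single energy and leaves diffusion open, and we use none of its results. What we add is the continuum model with correlated disorder, the case $d=2$, the estimates at two energies, and the identification of the evolution at a fixed time.

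\section{Outline of the proof}

\subsection{Notation and the finite model}
Fix a small $\nu=\nu(d)>0$, and odd integers $P\asymp\eps^{-\nu}$, $P\ge\eps^{-\nu}$, and $L\asymp e^P$. We take $c=\nu/2$, so that $t_\eps\le e^{\sqrt P}$. Constants in $\lesssim$ may depend on the fixed data. We write $X\prec Y$ if $|X|\lesssim P^CY$, where $C$ depends only on $d$, and not on $\nu$. By choosing $\nu$ last, we absorb these losses into any fixed power of $\eps$. An event holds with \emph{overwhelming probability} if its complement has probability $\lesssim_ne^{-nP}$ for every $n$. We may intersect $e^{CP}$ such events. Set
\[
\delta=\eps^{1/20},\qquad\omega=\eps^{5/6},\qquad p_\pm=p\pm k/2,\qquad D=-i\nabla .
\]

Let $\Op_k(b)=\Op(e^{ik\cdot x}b(p))$. It sends the plane wave $p_-$ to $b(p)$ times the plane wave $p_+$. By stationarity, $\cE_t[\Op_k(b)]=\Op_k(\cE_{t,k}b)$ for a linear map $\cE_{t,k}$. Likewise \eqref{boltz} sends $e^{ik\cdot x}b$ to $e^{ik\cdot x}\cB_{t,k}b$. Both maps are contractions on $L^2$ and $L^\infty$. For $\cE_{t,k}$ this is because $\cE_t$ contracts the Hilbert--Schmidt and operator norms.

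Let $\Lambda=(P^{-1}\Z/L\Z)^d$. Its momenta form the grid $\Lambda^*$ of spacing $2\pi/L$ in the torus $\mathbf T=[-\pi P,\pi P)^d$. We write $\sum^*=(2\pi/L)^d\sum$. On $\mathbf T$ we modify $e(p)$ for $|p|\ge P$, so that it is smooth, even and periodic, is at least $P^2/2$ there, and has derivatives $\prec1$. The finite model is $e(D)+\eps V$ on $\ell^2(\Lambda)$, where $V$ is Gaussian with covariance $R(x-y)$. It defines $\cE^\Lambda_{t,k}b(p)$ for $k,p_-\in\Lambda^*$.

For vectors and matrices on $\Lambda$, $\|\cdot\|_q$ is the entrywise $\ell^q$ norm and $\|\cdot\|$ is the operator norm on $\ell^2$. The entrywise product is $\circ$, the basis vectors are $\one_x$, and $J_w=\one_w\one_w^T$. Functions on $\Lambda$ are identified with diagonal matrices.

\subsection{The two main propositions}
Call $b$ \emph{admissible} if it is supported in a fixed annulus and $\|b\|_{C^n}\lesssim_nP^{n+d/2}$ for all $n$.

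\begin{proposition}\label{reduce}
Let $b$ be admissible and $t\le t_\eps$. Then $\cE_{t,k}b(p)$ is continuous in $(k,p)$ and
\begin{equation}\label{CS}
|\cE_{t,k}b(p)|^2\le\cE_{t,0}\big[|b(\cdot+k/2)|^2\big](p_-).
\end{equation}
If $|k|,|p|\lesssim1$ and $(k',p')$ is a grid point within $O(1/L)$ of $(k,p)$, then $\cE_{t,k}b(p)-\cE^\Lambda_{t,k'}b(p')\prec\eps$.
\end{proposition}

\begin{proposition}\label{finite}
Let $b$ be admissible, $t\le e^{\sqrt P}$, $k\in\Lambda^*$ and $|k|\le2\eps^{4/3}$. Let $E_0$ lie in a fixed compact subset of $(0,\infty)$. For every $n$,
\[
\sideset{}{^*}\sum_{|e(p)-E_0|\le\omega}|\cE^\Lambda_{t,k}b(p)-\cB_{t,k}b(p)|^2\prec\omega\,(\delta^{1/4}+P^{-n})^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $b$ be supported in $\mathcal A$ with $\|b\|_{H^1}=1$, and let $|k|\le\eps^{4/3}$. We claim that
\begin{equation}\label{mode}
\|\cE_{t,k}b-\cB_{t,k}b\|_{L^2}\lesssim1/P .
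\end{equation}
Mollifying at scale $1/P$ costs $O(1/P)$ and makes $b$ admissible. Differentiating \eqref{boltz} in polar coordinates and using the maximum principle shows that $\cB_{t,k}b(p)$ is Lipschitz in $(k,p)$ with constant $\prec\br t^2$, so rounding to the grid is harmless. Sum Proposition \ref{finite} over $O(1/\omega)$ windows and apply Proposition \ref{reduce}. On any fixed annulus $\mathcal A'$ we get
\begin{equation}\label{inner}
\|\cE_{t,k}b-\cB_{t,k}b\|_{L^2(\mathcal A')}\lesssim P^{-d-2}.
\end{equation}
Now take a smooth radial $\varphi\ge0$, equal to $1$ near $\mathcal A$ and supported in an annulus $\mathcal A'$. Then $\cB_{t,0}\varphi=\varphi$ and $\cE_{t,0}\varphi\ge0$. Also $\int\cE_{t,0}\varphi\le\int\varphi$, since the adjoint $\cE_{-t,0}$ contracts $L^\infty$. By \eqref{inner} for $\varphi$, the mass of $\cE_{t,0}\varphi$ outside $\mathcal A'$ is $O(P^{-d-2})$. By \eqref{CS}, the $L^2$ norm of $\cE_{t,k}b$ outside a slightly larger annulus is $O(1/P)$. This proves \eqref{mode}.

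Put $h_k=(\cE_{t,k}-\cB_{t,k})\hat a_0(k,\cdot)$. Using \eqref{mode} for $|k|\le\eps^{4/3}$ and contractivity otherwise, we have $\|h_k\|_{L^2}\lesssim n_{a_0}(k)/P$. Plancherel's theorem gives \eqref{mainHS}. The left side of \eqref{mainpsi} is at most $\iint|h_k(p)\hat\psi_0(p_+)\hat\psi_0(p_-)|\dd p\dd k$, so we may take $\phi(p)=\frac12\int(|h_k(p_+)|+|h_k(p_-)|)\dd k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heat}]
The operators $\Op(a(x/\ell,p))$ are uniformly bounded, so we may assume $\hat\psi_0\in C_c^\infty$. Then the right side of \eqref{mainpsi} tends to zero. On the sphere of energy $E$ we have $\cB_{t,k/\ell}=\exp(s(is^{-1/2}k\cdot p-2\sC_E))$ with $s=\eps^2t\to\infty$. Zero is a simple isolated eigenvalue of the bounded operator $\sC_E\ge0$ (Appendix \ref{appB}). Second order perturbation theory gives
\[
\cB_{t,k/\ell}\,b\to\br b_E\exp\big(-\br{(k\cdot p)(2\sC_E)^{-1}(k\cdot p)}_E\big)\quad\text{in }L^2(\mu_E).
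\]
Integrate in $k$ and $E$ by dominated convergence.
\end{proof}

Section \ref{secflow} introduces the flow and states the main resolvent estimate, which is proved in Section \ref{secboot}. Section \ref{sectime} deduces Proposition \ref{finite}. The appendices contain the deterministic estimates and the proof of Proposition \ref{reduce}.

\section{The resolvent flow and its ladder approximation}\label{secflow}

\subsection{The flow}
Let $\cM$ be the space of matrices on $\Lambda$ which vanish for $|x-x'|>P^2$, with norm $\|\cdot\|_2$. Let $\Pi$ be the orthogonal projection onto $\cM$. An operator on $\cM$ is \emph{symmetric} if it is so for the bilinear pairing $A\cdot A'=\sum A_{xx'}A'_{xx'}$.

We have an orthogonal decomposition $\cM=\bigoplus_{k\in\Lambda^*}\cM_k$. Here $\cM_k$ consists of the $\Op_k(b)$ for which $b$ is a trigonometric polynomial on $\mathbf T$ with frequencies $|h|\le P^2$. We identify $\cM_k$ with this space of symbols, on which the $L^1$, $L^\infty$ and $C^3$ norms are comparable up to $P^C$. For a distribution $u$ on $\mathbf T$, $\Pi u$ is the truncation of its Fourier series to these frequencies. Define
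\[
(\cS A)_{xx'}=R(x-x')A_{xx'} .
\]
On symbols, $\cS\Pi u=\hR_P*u$, where $\hR_P\ge\hR\ge0$ is the periodization of $\hR$.

Fix $E_0$, and put $\mu=\mu_{E_0}$ and $I=[E_0-3\omega,E_0+3\omega]$. Define symmetric matrices in $\cM_0$ by
\[
m=\Pi(e-E_0-i0)^{-1},\qquad N=\im m=\Pi\mu,\qquad\Sigma=\cS m,\qquad\Gamma=\cS N=\hR_P*\mu .
\]
The symbols $\Sigma$ and $\Gamma$ have uniformly bounded derivatives. We have $\Gamma\ge0$, and $\Gamma\gtrsim1$ near the sphere $e=E_0$ because $\hR(0)>0$.

Let $V_\tau$, $0\le\tau\le\eps^2$, be a Brownian motion in $\R^\Lambda$ with covariance $\tau R(x-y)$. Fix $\eta_0\in[e^{-\sqrt P},\eps^2]$. For $E\in I$ set
\[
\sigma=\eps^2-\tau,\quad\eta=\eta_0+\sigma,\quad z=E+i\eta_0,\quad H_\tau=e(D)+V_\tau-\sigma\Sigma,\quad G=(H_\tau-z)^{-1}.
\]
Then $H_{\eps^2}$ is the finite model, $G^T=G$, and $\|G\|\le1/\eta_0$. We will often use $\eta\le2\eps^2$ and $\int\mathrm d\tau/\eta\prec1$. With $\Xi=\Pi G-m$, It\^o's formula reads
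\begin{equation}\label{dG}
\mathrm dG=-\sum_wGJ_wG\dd V_\tau(w)+G(\cS\Xi)G\dd\tau .
\end{equation}

Given $E_1,E_2\in I$, we use subscripts for the corresponding objects, and define symmetric operators on $\cM$ by
\[
TA=\Pi(G_1^*AG_2),\qquad\widetilde TA=\Pi(GAG).
\]
By \eqref{dG},
\begin{equation}\label{dT}
\mathrm dT=(T\cS T+\mathcal D)\dd\tau+\sum_w\mathcal N_w\dd V_\tau(w).
\end{equation}
Here $\mathcal D$ is the sum of the two terms obtained from $T$ by replacing one resolvent $G$ with $G(\cS\Xi)G$, and $\mathcal N_w$ is defined in the same way with $-GJ_wG$. Both are symmetric. The operator $\widetilde T$ satisfies an equation of the same form. Finally, put
\[
\zeta=(z_2-\bar z_1)/2i,\qquad W=\zeta+\sigma\Gamma\in\cM_0 .
\]
The resolvent identity gives the Ward identity
\begin{equation}\label{ward}
G_1^*WG_2=(G_2-G_1^*)/2i,\qquad TW=N+(\Xi_2-\Xi_1^*)/2i .
\end{equation}

\subsection{The ladder superoperator}
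On $L^2(\mu)$ let
\[
\sC u(p)=\int\hR_P(p-q)(u(p)-u(q))\dd\mu(q),\qquad\sR=\big(W-\tfrac i2k\cdot p+\tau\sC\big)^{-1}.
\]
Define $K=K_\tau$ on $\cM_k$ by $Kb=\Pi[(\sR b)\mu]$. Since $\partial_\tau\sR=\sR(\Gamma-\sC)\sR$, and $\sR W=1$ when $k=0$, we have
\begin{equation}\label{dK}
\partial_\tau K=K\cS K,\qquad KW=N .
\end{equation}
The pairing of $b\in\cM_k$ with $b'\in\cM_{-k}$ is $|\Lambda|(2\pi P)^{-d}\int b(p)b'(-p)\dd p$. Thus $K$ is symmetric, because $\sR$ is symmetric and invariant under $(k,p)\mapsto(-k,-p)$.

\subsection{A norm adapted to the Ward identity}
Functions $f$ on $\Lambda$ act on $\cM$ by left multiplication, and this action commutes with $\cS$. Put $[f]=\eps^{-1}\||D|f\|_2$. For $d\ge2$ we have $|\Lambda|^{-1}\sum_{k\ne0}|k|^{-2}\prec1$, so
\begin{equation}\label{sob}
\|f(\cdot+h)-f\|_2\le\eps|h|[f],\qquad\|f-\operatorname{mean}f\|_\infty\prec\eps[f].
\end{equation}
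A \emph{test pair} is $u=(r,f)$, where $r\in\cM$ and $f$ is taken modulo constants. It should be thought of as $r+fW$. Its norm is given by
\begin{equation}\label{norm}
\|u\|_\tau^2=\eta^{-1}\|r\|_2^2+[f]^2 .
\end{equation}
For a symmetric operator $X$ on $\cM$ and $u'=(r',g)$, define
\begin{align*}
X\br u&=Xr+[X,f]W,\\
X\br{u',u}&=r'\cdot Xr+r'\cdot[X,f]W+r\cdot[X,g]W-\tfrac12W\cdot[[X,g],f]W .
\end{align*}
Let $\tn X_\tau$ be the norm of this symmetric bilinear form with respect to \eqref{norm}. Then $\eta\|X\|\le\tn X_\tau$ and $\|X\br u\|_2\le\eta^{-1/2}\tn X_\tau\|u\|_\tau$. By symmetry of $X$, the last term of the form equals $fW\cdot[X,g]W$. It follows that, for any function $\varphi$,
\begin{equation}\label{gauge}
X\br{(-\varphi W,\varphi)}=-\varphi XW,\qquad X\br{u',(-\varphi W,\varphi)}=-r'\cdot\varphi XW .
\end{equation}

The next two lemmas are deterministic. They are proved in Appendices \ref{appB} and \ref{appI}.

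\begin{lemma}\label{ladder}
\begin{enumerate}
\item[(a)] $\|K\|\prec\eps^{-2}+(\eta+|\zeta|)^{-1}$. If $\lambda\ge1$, and $|k|\ge\lambda\eps\eta^{1/2}$ or $|\zeta|\ge\lambda\eta$, then $\|K|_{\cM_k}\|\prec\lambda^{-1/4}/\eta$.
\item[(b)] For $A\in\cM_k$ and $j=1,2$, we have $\int_I\|KA\|_2\dd E_j\prec\|A\|_2$ and $\int_I\|KA\|_2^2\dd E_j\prec\|A\|_2^2/\eta$.
\item[(c)] Suppose $|\zeta|\le\eta$. Then $K\br{(0,g),(0,f)}\prec[g][f]$. There is also a linear map $u\mapsto\varphi$ with
\[
\eta^{1/2}\|\varphi\|_2+[\varphi]+\eps\|K\br u-\varphi N\|_2\prec\|u\|_\tau .
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{initial}
At $\tau=0$,
\[
\|G\|_\infty\prec1,\quad\|\Xi\|_\infty\prec\omega,\quad\eps^2\|G\one_x\|_4^4\prec\eps^{1/3},\quad\eps^2(\|\widetilde T\|+\|T-K\|)\prec\eps^{1/6}.
\]
If $|\zeta|\le\eta$ then $\tn{T-K}_0\prec\eps^{1/18}$. For $A\in\cM_k$ we have $\int_I\|TA\|_2\dd E_1\prec\|A\|_2$.
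\end{lemma}

Our main estimate is that bounds of this kind persist.

\begin{proposition}\label{flow}
With overwhelming probability, for all $\tau\le\eps^2$, $E,E_1,E_2\in I$ and $x\in\Lambda$, we have $\|G\|_\infty\prec1$ and
\begin{equation}\label{boot}
\|V_\tau\|_\infty\le\eps P,\quad\|\Xi\|_\infty\le\delta^{3/2},\quad\|G\one_x\|_4\le\delta\eta^{-1/4},\quad\eta\|T-K\|\le\delta^{3/4}.
\end{equation}
\end{proposition}

\section{Propagating the resolvent bounds}\label{secboot}

Fix $E_1,E_2$. Along with \eqref{boot} we propagate
\begin{equation}\label{boot2}
\eta\|\widetilde T\|\le\delta^{3/4},\qquad\tn{T-K}_\tau\le\delta^{3/4}\ \text{ as long as }|\zeta|\le\eta .
\end{equation}
Let $\tau_*$ be the first time at which \eqref{boot} or \eqref{boot2} fails for one of the energies $E_i$ or one of the four pairs $(E_i,E_j)$. All stochastic integrals below are stopped at $\tau_*$. We use the following form of the matrix Freedman inequality; compare \cite{Tr}.

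\begin{lemma}\label{mart}
Let $X=\int_0^{\tau_1}\sum_wA_w\dd V_\tau(w)$, where the $A_w$ are adapted matrices whose dimensions and norms are at most $e^{CP}$. With overwhelming probability,
\[
\|X\|^2\prec e^{-P^2}+\int_0^{\tau_1}\Big(\Big\|\sum_wA_w^*A_w\Big\|+\Big\|\sum_wA_wA_w^*\Big\|\Big)\dd\tau .
\]
\end{lemma}
\begin{proof}
By dilation we may assume that $A_w$ is Hermitian. The covariance matrix $R$ has norm $\prec1$. Let $v_\tau=\int_0^\tau\|\sum A_w^2\|$. Since $\tr(e^{sX}Ae^{(1-s)X}A)\le\tr(e^XA^2)$ for $0\le s\le1$, It\^o's formula shows that $\exp(-\frac12\lambda^2\|R\|v_\tau)\tr e^{\lambda X_\tau}$ is a supermartingale for real $\lambda$. So, with overwhelming probability, $\lambda\|X\|\le P^2+\frac12\lambda^2\|R\|v_{\tau_1}$ for all $\lambda=2^j$ with $|j|\le P^2$. Optimize in $j$.
\end{proof}

\subsection{Bounds before the stopping time}
Let $\mathcal G$ denote the matrices $AG_jA'$ and $A\overline G_jA'$, where $A,A'$ have bandwidth and entries $\prec1$ and may be random. This class is closed under transposition.

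\begin{lemma}\label{basic}
For $\tau\le\tau_*$ and $Y,Y'\in\mathcal G$,
\begin{equation}\label{G1}
\|Y\|\prec\eta^{-1},\quad\|Y\one_x\|_2\prec\eta^{-1/2},\quad\|Y\one_x\|_4\prec\delta\eta^{-1/4},\quad\|Y\|_{2\to4}\prec\eta^{-3/4}.
\end{equation}
These bounds use only \eqref{boot}. Moreover, for every matrix $Z$ and function $f$,
\begin{equation}\label{G2}
\|Y\circ(ZY')\|_2\prec\delta\eta^{-1}\|Z\|_2,\qquad\|[Y,f]\|_2\prec\eta^{-1}[f].
\end{equation}
\end{lemma}
\begin{proof}
Take equal energies, so that $W=\eta_0+\sigma\Gamma>0$. We have $\Gamma(p)+(e(p)-E)^2\gtrsim1$, and $H_\tau-z$ is within $\prec\eps$ of $e(D)-E$ in norm. Hence
\begin{equation}\label{ell}
\eta\|v\|_2^2\lesssim\|W^{1/2}v\|_2^2+\eta\|(H_\tau-z)v\|_2^2 .
\end{equation}
With \eqref{ward} and complex conjugation, this gives
\begin{equation}\label{GG}
GWG^*=\im G,\qquad\eta GG^*\lesssim\im G+\eta .
\end{equation}
Since $G_{xx}\prec1$, the first two bounds in \eqref{G1} follow. The third is part of \eqref{boot}. The fourth follows by interpolating the $2\to2$ and $2\to\infty$ norms. The first bound in \eqref{G2} is H\"older's inequality in each row, with the last two bounds of \eqref{G1}.

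For the commutator, let $[f]=1$ and $F=[G,f]$. Expand $A$ in translations, where $A$ is either $e(D)$ or a band matrix as above. Then \eqref{sob} and \eqref{G1} give
\begin{equation}\label{comm}
\|[A,f]G\|_2+\|G[A,f]\|_2\prec\eps\eta^{-1/2}.
\end{equation}
In particular it suffices to treat $Y=G$. By \eqref{boot2} and Lemma \ref{ladder}(c),
\[
\tr(F^*[WGW,f])=-2\,T\br{(0,\bar f),(0,f)}\prec1 .
\]
The Leibniz rule and \eqref{comm} give $\|W^{1/2}FW^{1/2}\|_2^2\prec1+\eps\eta^{3/2}\|F\|_2$. The matrices $(H_\tau-z)F=-[H_\tau,f]G$ and $F(H_\tau-z)=-G[H_\tau,f]$ also satisfy \eqref{comm}, as $V_\tau$ commutes with $f$. Apply \eqref{ell} to the columns of $F$ and then to the rows of $W^{1/2}F$. The result is $\eta^2\|F\|_2^2\prec1+\eps\eta^{3/2}\|F\|_2$, so $\eta\|F\|_2\prec1$.
\end{proof}

\subsection{The Riccati equation}
Let $\theta=\cS TW-\Gamma$. By \eqref{ward}, $\|\theta\|_\infty\lesssim\delta^{3/2}$. For fixed test pairs, \eqref{dT}, the Leibniz rule for commutators and $\partial_\tau W=-\Gamma$ give
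\begin{equation}\label{dform}
\mathrm d\big(T\br{u',u}\big)=\big(T\br{u'}\cdot\cS T\br u+\mathcal W(u',u)\big)\dd\tau+\sum_w\mathcal N_w\br{u',u}\dd V_\tau(w),
\end{equation}
where
\[
\mathcal W(u',u)=\mathcal D\br{u',u}+r'\cdot[T,f]\theta+r\cdot[T,g]\theta-\theta\cdot[[T,g],f]W .
\]
We used that $[T,g]$ is antisymmetric and $[[T,g],f]$ is symmetric. By \eqref{dK}, $K$ satisfies \eqref{dform} without $\mathcal W$ and $\mathcal N_w$.

\begin{lemma}\label{errors}
Let $\tau\le\tau_*$. Let $u,u'$ range over the unit ball of $\|\cdot\|_\tau$, with $f=g=0$ unless $|\zeta|\le\eta$. Then
\[
\mathcal W(u',u)\prec\delta^{3/2}/\eta,\qquad\sum_w\sup_{u'}|\mathcal N_w\br{u',u}|^2\prec\delta^2/\eta .
\]
The same bounds hold for $\widetilde T$, with $f=g=0$.
\end{lemma}
\begin{proof}
Write the two indices of an operator on $\cM$ as $(x,x+h)$ and $(y,y+h')$. There are $\prec1$ choices of $h,h'$, so we fix them. The kernel of $T$ becomes $(Y\circ Y')_{xy}$ with $Y,Y'\in\mathcal G$. The matrix $W$ becomes a constant, which is $\prec\eta$ if $|\zeta|\le\eta$, and $r$ becomes a function with $\|r\|_2\le\eta^{1/2}$. Thus $u$ enters each term through a weight $\mathsf m_{xy}$ equal to $r_x$, $r_y$ or $\eta(f_y-f_x)$, and $u'$ enters through a similar weight $\mathsf m'$. Lemma \ref{basic} and the Leibniz rule give
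\[
\|\mathsf m\circ Y\|_2\prec1,\qquad\|\mathsf m'\circ(Y'Y'')\|_2\prec\eta^{-1}.
\]
The terms of $\mathcal D\br{u',u}$ have the form $\delta^{3/2}(\mathsf m\circ Y)\cdot(\mathsf m'\circ(Y'Y''))$. The terms containing $\theta$ have the form $\delta^{3/2}\eta^{-1}(\mathsf m\circ Y)\cdot(\mathsf m'\circ Y')$, where $\delta^{-3/2}\theta$ has been absorbed into $Y'$. Cauchy--Schwarz gives the first bound.

The terms of $\mathcal N_w\br{u',u}$ have the form
\[
c_w=\sum_{x,y}\mathsf m'_{xy}Y'_{xw}Z_{xy}Y''_{yw},\qquad Z=\mathsf m\circ Y,\quad\|Z\|_2\prec1 .
\]
Choose $g$ with mean zero. After splitting $g_y-g_x$ and transposing if necessary, we may assume that $\mathsf m'_{xy}$ is $r'_x$ or $\eta g_x$. In the first case \eqref{G2} gives
\[
\sum_w\sup_{u'}|c_w|^2\le\eta\,\|Y'\circ(ZY'')\|_2^2\prec\delta^2/\eta .
\]
In the second case \eqref{sob} gives $c_w\prec\eps\eta^{1/2}\|ZY''\one_w\|_2$, and the sum of squares is $\prec\eps^2/\eta$.
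\end{proof}

In the next three lemmas $\tau_1$ is a deterministic time. The conclusions hold at time $\tau_1$, with overwhelming probability, on the event $\tau_1\le\tau_*$.

\begin{lemma}\label{impT}
We have $\eta\|T-K\|+\eta\|\widetilde T\|\prec\delta$. If $|\zeta|\le\eta$, then $\tn{T-K}_{\tau_1}\prec\delta$.
\end{lemma}
\begin{proof}
Put $X=T-K$. Given a test pair $u=(r,f)$, let $u_\tau=(r_\tau,f)$ solve $\partial_\tau r_\tau=-\cS K_\tau\br{u_\tau}$ with $u_{\tau_1}=u$. By \eqref{dK}, $K_\tau\br{u_\tau}$ is constant, so
\begin{equation}\label{back}
r_\tau=r+(\tau_1-\tau)\cS K_{\tau_1}\br u .
\end{equation}
This choice removes the terms linear in $X$ from \eqref{dform}:
\[
\mathrm d\big(X\br{u'_\tau,u_\tau}\big)=\big(X\br{u'_\tau}\cdot\cS X\br{u_\tau}+\mathcal W(u'_\tau,u_\tau)\big)\dd\tau+\sum_w\mathcal N_w\br{u'_\tau,u_\tau}\dd V_\tau(w).
\]
Suppose that $u,u'$ range over a deterministic subspace on which
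\begin{equation}\label{stable}
\|u_\tau\|_\tau\prec\|u\|_{\tau_1}\qquad(\tau_0\le\tau\le\tau_1).
\end{equation}
For unit pairs the drift is $\prec\delta^{3/2}/\eta$, by \eqref{boot}, \eqref{boot2} and Lemma \ref{errors}. In an orthonormal basis the martingale is a symmetric matrix, and Lemma \ref{errors} bounds both sums in Lemma \ref{mart} by $\prec\delta^2/\eta$. So $X\br{u'_\tau,u_\tau}$ changes by $\prec\delta$ on $[\tau_0,\tau_1]$, simultaneously for all unit pairs in the subspace.

Suppose first that $|\zeta|\le\eta(\tau_1)$, and take $\tau_0=0$. Given a unit pair $u$, let $\tilde u=u+(-\varphi W,\varphi)$, with $\varphi$ from Lemma \ref{ladder}(c) at time $\tau_1$. Then $\|\tilde u\|_{\tau_1}\prec1$, and $\|K_{\tau_1}\br{\tilde u}\|_2\prec1/\eps$ by \eqref{gauge}. Since $\tau_1-\tau\le\eta(\tau)\lesssim\eps\,\eta(\tau)^{1/2}$, \eqref{back} gives $\|\tilde u_\tau\|_\tau\prec1$. The argument above therefore applies with the linear maps $u\mapsto\tilde u_\tau$. With Lemma \ref{initial} it gives $X\br{\tilde u',\tilde u}\prec\delta$ at time $\tau_1$. By \eqref{gauge} and \eqref{ward},
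\[
X\br{\tilde u',\tilde u}-X\br{u',u}\prec\|XW\|_\infty\le\delta^{3/2}.
\]
Thus $\tn X_{\tau_1}\prec\delta$.

If $|\zeta|>\eta(\tau_1)$, let $\tau_0$ be the time at which $\eta=|\zeta|$, or $0$ if there is none. At $\tau_0$ we have $\eta\|X\|\prec\delta$, by the first case or by Lemma \ref{initial}. Since $\tau_1-\tau_0\le\min(|\zeta|,\eps^2)$, Lemma \ref{ladder}(a) gives \eqref{stable} for pairs with $f=0$. Hence $\eta\|X\|\prec\delta$ at $\tau_1$. For $\widetilde T$, repeat the argument with $K=0$, $f=0$ and $\tau_0=0$.
\end{proof}

\subsection{The fourth moment}

\begin{lemma}\label{imp4}
We have $\|G\|_\infty\prec1$ and $\|G\one_y\|_4\prec\delta^{11/8}\eta^{-1/4}$ for all $y$.
\end{lemma}
\begin{proof}
Let $Q_{xy}=|G_{xy}|^2$. This is the compression of $T$, at equal energies, to diagonal matrices. Split a function $v$ on $\Lambda$ at the frequency $k_*=\delta^{-4}\eps\eta^{1/2}\in[1/L,1]$. The low frequency part has $\ell^2$ norm $\lesssim k_*^{d/2}\|v\|_1\le k_*\|v\|_1$, because $d\ge2$. Lemma \ref{ladder}(a) and \eqref{boot} therefore give
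\[
\eta\|Qv\|_2\prec\delta^{3/4}\|v\|_2+k_*\|v\|_1 .
\]
For $v=Q\one_y$ we have $\|v\|_2\le\delta^2\eta^{-1/2}$ and $\|v\|_1\prec\eta^{-1}$. Hence $\|Q^2\one_y\|_2\prec\delta^{11/4}\eta^{-3/2}$.

Let $F$ be the martingale part of \eqref{dG}. Lemma \ref{mart}, applied to each entry, gives $|F_{xy}|^2\prec e^{-P^2}+\int(Q^2)_{xy}\dd\tau$. By Minkowski's inequality, $\|F\one_y\|_4^2\prec\delta^{11/4}\eta^{-1/2}$. The drift satisfies $\|G(\cS\Xi)G\one_y\|_4\prec\delta^{3/2}\eta^{-5/4}$ by \eqref{G1}. The initial value contributes $\prec\eps^{1/12}\eta^{-1/4}$, and $\eps^{1/12}\le\delta^{11/8}$. This proves the $\ell^4$ bound. The entrywise bound follows in the same way from $(Q^2)_{xy}\le\delta^4/\eta$ and $\|G(\cS\Xi)G\|_\infty\prec\delta^{3/2}/\eta$.
\end{proof}

\subsection{The local law}

\begin{lemma}\label{impXi}
We have $\|\Xi\|_\infty\prec\delta^2$.
\end{lemma}
\begin{proof}
Put $\cL=\widetilde T\cS$ and $s=\tau_1-\tau\le\sigma$. We first show that
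\begin{equation}\label{inverse}
\|(1-s\cL)^{-1}\|_{\infty\to\infty}\prec1 .
\end{equation}
By \eqref{boot2}, $\|s\cL\|\le1/2$. As $\dim\cM\le e^{CP}$, the terms of the Neumann series of order $n\ge P^2$ are negligible. For the other terms, write $\cS A=\sum_w\phi_wA\phi_w$ with real diagonal $\phi_w$, and consider the positive map $\Phi A=s\cS(GAG^*)$. Then $(s\cS\widetilde T)^nA=\sum_jC_jAC_j^T$, where $C_j$ runs over the products of $n$ matrices $s^{1/2}\phi_wG$, and $\sum_jC_jC_j^*=\Phi^n1$. The operator Cauchy--Schwarz inequality gives $\|(s\cS\widetilde T)^nA\|\le\|\Phi^n1\|\|A\|$. By \eqref{GG} and $\cS\im G\le\Gamma+\delta$, we have
\[
\Phi\Gamma\le\Gamma+\delta,\qquad\Phi1\le C(\Gamma+\delta),\qquad\text{so}\quad\Phi(\Gamma+\delta)\le(1+C\delta)(\Gamma+\delta).
\]
Thus $\|\Phi^n1\|\lesssim1$ for $n\le P^2$. The operator norm and $\|\cdot\|_\infty$ are comparable on $\cM$ up to $P^C$, and $\|s\widetilde T\|_{\infty\to\infty}\prec1$ by \eqref{G1}. Since $(s\cL)^{n+1}=s\widetilde T(s\cS\widetilde T)^n\cS$, \eqref{inverse} follows.

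Write \eqref{dG} and \eqref{dT} as
\[
\mathrm d\Xi=\cL\Xi\dd\tau+\sum_w\Xi_w\dd V_\tau(w),\qquad\mathrm d\cL=(\cL^2+\cL')\dd\tau+\sum_w\cL_w\dd V_\tau(w).
\]
The process $Y=(1-s\cL)^{-1}\Xi$ equals $\Xi$ at time $\tau_1$, and $\|Y\|_\infty\prec\delta^{3/2}$. When we differentiate $(1-s\cL)Y=\Xi$, the term $\cL\Xi$ cancels. We find $\mathrm dY=Y'\dd\tau+\sum_wY_w\dd V_\tau(w)$, with
\[
(1-s\cL)Y_w=\Xi_w+s\cL_wY,\qquad(1-s\cL)Y'=s\cL'Y+s\sum_{w,w'}R(w-w')\cL_wY_{w'} .
\]
Here $(\Xi_w)_{xx'}=-G_{xw}G_{wx'}$ and
\[
(\cL_wA)_{xx'}=-G_{xw}(G(\cS A)G)_{wx'}-(G(\cS A)G)_{xw}G_{wx'} .
\]
By H\"older's inequality and \eqref{G1}, an entry of $\Xi_w$ has norm at most $\delta^2\eta^{-1/2}$ in $\ell^2_w$, and an entry of $s\cL_wY$ has norm $\prec\delta^{5/2}\eta^{-1/2}$. By \eqref{inverse} and Minkowski's inequality,
\begin{equation}\label{Yw}
\max_{y,y'}\sum_w|(Y_w)_{yy'}|^2\prec\delta^4/\eta .
\end{equation}
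Next, $\|s\cL'Y\|_\infty\prec\delta^3/\eta$ by \eqref{G1}. For the last term in the equation for $Y'$, apply Cauchy--Schwarz in $w$ with \eqref{Yw}, and then in $(y,y')$. The first half of $\cL_w$ contributes to the $(x,x')$ entry
\[
\prec s\,\delta^2\eta^{-1/2}\sum_{|y-y'|\le P^2}\Big(\sum_w|G_{xw}G_{wy}|^2\Big)^{1/2}|G_{y'x'}|\prec\delta^2/\eta ,
\]
and the second half is symmetric. So $\|Y'\|_\infty\prec\delta^2/\eta$. Initially $\|Y\|_\infty\prec\omega$. Integrate, and apply Lemma \ref{mart} to each entry using \eqref{Yw}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
With overwhelming probability, $\sup_\tau\|V_\tau\|_\infty\le\eps P/2$ and $\tau\mapsto V_\tau$ is $\frac13$-H\"older with constant $P$. Apply the last three lemmas at every point of a time grid of spacing $e^{-C'P}$ containing $0$. At each grid point up to $\tau_*$, the bounds \eqref{boot} and \eqref{boot2} hold with half of their right sides. The quantities involved are Lipschitz in $(\tau,V_\tau)$ with constant $e^{CP}$. If $C'$ is large, the bounds therefore hold with a margin until the next grid point. By induction they never fail. The quantities in the proposition are also Lipschitz in the energies, so a union bound over a net in $I^2$ finishes the proof.
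\end{proof}

\section{From resolvents to a fixed time}\label{sectime}

We now prove Proposition \ref{finite}. Set $\eta_0=\min(\eps^2,1/t)$. We work on the event of Proposition \ref{flow}. Its complement is negligible in expectations, since all integrands are bounded by $e^{CP}$. Let $\|Z\|_*=(2\pi/L)^{d/2}\|Z\|_2$, with inner product $\br{\cdot,\cdot}_*$. Then $\|\Op_k(b)\|_*^2=\sum^*|b|^2$, and $\|Y\|_*\prec\eta^{-1/2}$ for $Y\in\mathcal G$. Elements of $\cM_k$ have entries $\prec\|\cdot\|_*$. Admissibility gives $\|b-\Pi b\|_{L^\infty}\lesssim_nP^{-n}$, so we may replace $\Op_k(b)$ by $A=\Op_k(\Pi b)\in\cM_k$.

\subsection{Integrating over the energies}
We need a local version of Kato's smoothing estimate \cite{Ka}.

\begin{lemma}\label{kato}
Let $\mathsf H$ and $X$ be bounded operators with $\im\mathsf H\le0$, and let $G(E)=(\mathsf H-E-i\eta_0)^{-1}$ with $\eta_0>0$. For any interval $I$,
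\[
\int_I\|XG(E)v\|^2\dd E\le4\pi\sup_{E\in I}\|XG(E)X^*\|\,\|v\|^2 .
\]
\end{lemma}
\begin{proof}
The kernel $i/(z-\bar z')=\int_0^\infty e^{is(z-\bar z')}\dd s$ is positive definite and has norm at most $2\pi$. The resolvent identity gives
\[
G(E)G(E')^*+\frac{2i}{z-\bar z'}\,G(E)(-\im\mathsf H)G(E')^*=\frac{G(E)-G(E')^*}{z-\bar z'} .
\]
Both kernels on the left are positive definite. Multiply by $X$ and $X^*$, restrict to $I\times I$, and use the $TT^*$ argument.
\end{proof}

Take $X=1$, $X=\one_x^T$ and $X=\operatorname{diag}(a)$ in turn, and note that $\|G\|_{4/3\to4}^2\le\|G\|_\infty\|G\|\prec1/\eta$. For $Z,a,v$ independent of $E$, we obtain
\begin{equation}\label{smooth}
\begin{gathered}
\int_I\|ZG\|_*^2\dd E\prec\eta^{-1}\|Z\|_*^2,\qquad\int_I\|\Pi(ZG)\|_*^2\dd E\prec\|Z\|_*^2,\\
\int_I\|a\,Gv\|_2^2\dd E\prec\eta^{-1/2}\|a\|_4^2\|v\|_2^2 .
\end{gathered}
\end{equation}
The same bounds hold for $G^*$ and for products in the other order. Define
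\[
\|F\|_{\rm av}^2=\omega^{-1}\,\E\iint_{I^2}\|F\|_*^2\dd E_1\dd E_2 .
\]

\begin{lemma}\label{L2}
For every $\tau$, $\|(T-K)A\|_{\rm av}\prec\delta^{1/4}\eta^{-1/2}$.
\end{lemma}
\begin{proof}
Let $X=T-K$. By \eqref{smooth} and Lemma \ref{ladder}(b), both $TA$ and $XA$ have norm $\prec\eta^{-1/2}$. At $\tau=0$, the $L^1$ and $L^\infty$ bounds in Lemmas \ref{ladder}(b) and \ref{initial} give $\|XA\|_{\rm av}\prec\eps^{1/12-1}$. We have
\[
\mathrm d(XA)=(X\cS TA+K\cS XA+\mathcal DA)\dd\tau+\sum_w\mathcal N_wA\dd V_\tau(w).
\]
The first drift term has norm $\prec\delta^{3/4}\eta^{-3/2}$. The set $|\zeta|\le\eta/\delta$ has measure $\lesssim\omega\eta/\delta$, and on it $\|K\cS XA\|_*\prec\delta^{3/4}\eta^{-2}$. Off this set, $\|K\|\prec\delta^{1/4}/\eta$. So the second drift term has norm $\prec\delta^{1/4}\eta^{-3/2}$.

In $\mathcal D$ and $\mathcal N_w$, consider the terms where $G_1$ is replaced, and integrate in $E_2$ first. The other terms are symmetric. The second bound in \eqref{smooth} gives $\|\mathcal DA\|_{\rm av}\prec\delta^{3/2}\eta^{-3/2}$. The $(x,x+h)$ entry of the term in $\mathcal N_wA$ is $-(\overline G_1)_{xw}(G_2A^T\overline G_1\one_w)_{x+h}$. The third bound in \eqref{smooth}, with $a$ a translate of $G_1\one_w$, gives $\sum_w\|\mathcal N_wA\|_{\rm av}^2\prec\delta^2\eta^{-2}$. Integrate in $\tau$ and use the It\^o isometry.
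\end{proof}

\subsection{The proof of Proposition \ref{finite}}
If $t\le\eps^{-11/12}$, Duhamel's formula shows that both evolutions are within $\prec\eps^{1/12}$ of $e^{itk\cdot p}b(p)$. So assume $t\ge\eps^{-11/12}$. Below, $p$ lies in the window $|e(p)-E_0|\le\omega$.

Let $0\le\chi\le1$ be a smooth cutoff at scale $\omega$, supported in $I$ and equal to $1$ for $|E-E_0|\le2\omega$. Put $\check\chi(s)=\frac1{2\pi}\int\chi(E)e^{iEs}\dd E$. For $t'\le t$ define
\begin{equation}\label{U}
U_\tau(t')=\frac1{2\pi i}\int\chi(E)e^{-it'z}G\dd E=\int_0^\infty\check\chi(s-t')e^{\eta_0(t'-s)}e^{-isH_\tau}\dd s .
\end{equation}
Since $\eta_0t\le1$, we have $\|U_\tau(t')\|\lesssim1$. Define also
\[
\mathcal I[F]=\frac1{4\pi^2}\iint\chi(E_1)\chi(E_2)e^{2t\zeta}F\dd E_1\dd E_2,\qquad F_\tau=G_1^*(A+\sigma\cS A^\sharp)G_2,\qquad A^\sharp=K_{\eps^2}A .
\]

\emph{Step 1: the end of the flow.} We have $\mathcal I[F_{\eps^2}]=U^*AU$ with $U=U_{\eps^2}(t)$. Write $H=H_{\eps^2}$. By \eqref{U}, $U=e^{-itH}\chi(H)+O(1/(\omega t))$. The operator $1-\chi(H)$ sends the normalized plane waves $p_\pm$ to vectors of norm $\lesssim\|V_{\eps^2}\|_\infty/\omega\prec\eps^{1/6}$. So the symbol of $\E\mathcal I[F_{\eps^2}]$ differs from $\cE^\Lambda_{t,k}b(p)$ by $\prec\eps^{1/12}+P^{-n}$.

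\emph{Step 2: the change along the flow.} Let $\rho=\Op_k(\varrho)$, with $\varrho$ supported in the window and $\|\rho\|_*=1$. We claim that
\begin{equation}\label{deriv}
\frac{\mathrm d}{\mathrm d\tau}\E\br{\rho,\mathcal I[F_\tau]}_*\prec\delta^{1/4}\omega^{1/2}/\eta .
\end{equation}
As in \eqref{back}, $K_\tau(A+\sigma\cS A^\sharp)=A^\sharp$. With $X=T-K$, the drift of $F_\tau$ is therefore
\[
G_1^*(\cS XA)G_2+\sigma G_1^*(\cS X\cS A^\sharp)G_2+F_\tau(\cS\Xi_2)G_2+G_1^*(\cS\Xi_1)^*F_\tau .
\]
In the first two terms we move the resolvents onto $\rho$, which produces $\rho'=\Pi(G_1\rho G_2^*)$. By \eqref{smooth} and \eqref{G1},
\[
\iint_{I^2}\|\rho'\|_*^2\prec\eta^{-1},\qquad\|\rho'\|_*\prec\eta^{-1/2}\|\rho G_2^*\|_*,\qquad\int_I\|\rho G_2^*\|_*\dd E_2\prec(\omega/\eta)^{1/2}.
\]
The first term satisfies \eqref{deriv} by Cauchy--Schwarz and Lemma \ref{L2}. For the second we use $\sigma\|X\|\le\delta^{3/4}$ and $\int_I\|A^\sharp\|_*\dd E_1\prec1$, and get $\prec\delta^{3/4}\omega^{1/2}/\eta$. The third term gives $\br{\rho G_2^*,F_\tau\,\cS\Xi_2}_*$, in which only $F_\tau$ depends on $E_1$. We have
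\[
\Big\|\int\chi(E_1)e^{it\bar z_1}F_\tau\dd E_1\Big\|_*\prec\|U_\tau(t)^*AG_2\|_*+\sigma\eta^{-3/2}\int_I\|A^\sharp\|_*\dd E_1\prec\eta^{-1/2}.
\]
So this term contributes $\prec\delta^{3/2}\omega^{1/2}/\eta$. The fourth is symmetric. This proves \eqref{deriv}. By duality, the symbols of $\E\mathcal I[F_{\eps^2}]$ and $\mathcal I[F_0]$ differ by $\prec\delta^{1/4}\omega^{1/2}$ in the $\sum^*$ norm on the window.

\emph{Step 3: the start of the flow.} The operator $U_0(t')$ is a Fourier multiplier. At $p_\pm$ its symbol is
\begin{equation}\label{U0}
\one_{t'>0}\,e^{-it'(e-\eps^2\Sigma)(p_\pm)}+O\big(\br{\omega t'}^{-2}+\eps e^{-c'\eps^2|t'|}\big)
\end{equation}
for some $c'>0$. Indeed, the range $|s-t'|>t'/2$ in \eqref{U} contributes $O(\br{\omega t'}^{-2})$. On the remaining range we replace $s$ by $t'$ in $e^{\eta_0(t'-s)+is\eps^2\Sigma}$, with error $O(\eps^2|s-t'|e^{-c'\eps^2t'})$, and use $\chi(e(p_\pm))=1$.

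Let $\beta_s=e^{s(ik\cdot p-2\eps^2\sC)}\Pi b\in L^2(\mu)$. At $\tau=\eps^2$ we have $\sR\Pi b=2\int_0^\infty e^{-2s\zeta}\beta_s\dd s$. Hence
\[
\mathcal I[F_0]=U_0(t)^*AU_0(t)+2\eps^2\int_0^\infty U_0(t-s)^*\Op_k\big(\hR_P*(\beta_s\mu)\big)U_0(t-s)\dd s .
\]
By \eqref{U0}, the symbol of this operator is, up to an error $\prec\eps^{1/6}$,
\[
e^{t(ik\cdot p-2\eps^2\Gamma(p))}\Pi b(p)+2\eps^2\int_0^te^{(t-s)(ik\cdot p-2\eps^2\Gamma(p))}\int\hR_P(p-q)\beta_s(q)\dd\mu(q)\dd s .
\]
Replace $\Pi b$, $\hR_P$, $\mu$ and $\beta_s$ by $b$, $\hR$, $\mu_{e(p)}$ and $\cB_{s,k}b$, also in the definition of $\Gamma$. The result is Duhamel's formula for $\cB_{t,k}b(p)$. Since $\Gamma(p)\gtrsim1$, Lemma \ref{stability} below shows that the replacement costs $\prec\eps^{1/6}+P^{-n}$, uniformly in $t$. The three steps together prove the proposition. \qed

\appendix

\section{Estimates for the linear Boltzmann equation}\label{appB}

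Here $\|\cdot\|$ is the norm of $L^2(\mu)$, and $u=\br u+u^\perp$ is the splitting into the mean and the rest. The sphere is connected and $\hR_P\gtrsim1$ near $0$. Chaining small caps therefore gives
\[
\br{u,\sC u}=\tfrac12\iint\hR_P(p-q)|u(p)-u(q)|^2\dd\mu\dd\mu\gtrsim\|u^\perp\|^2 ,
\]
and the same holds for $\sC_E$. Consequently
\begin{equation}\label{coer}
\eta\|u\|^2+\eps^2\|u^\perp\|^2\lesssim\re\br{u,\sR^{-1}u}.
\end{equation}
We also use the elementary bound
\begin{equation}\label{sublevel}
\mu\{|\zeta-\tfrac i2k\cdot p|\le s\}\lesssim\big(s/(|k|+|\zeta|)\big)^{1/2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{ladder}]
(a) We first show that, for any $\zeta$ with $0<\re\zeta\le\eps^2$,
\begin{equation}\label{Rbd}
\|\sR\|\lesssim\eps^{-2}+(\eta+|\zeta|+|k|^2/\eps^2)^{-1}.
\end{equation}
Let $u=\sR v$ and $\gamma^2=\|u\|\|v\|$. By \eqref{coer}, $\eta\|u\|\lesssim\|v\|$ and $\eps\|u^\perp\|\lesssim\gamma$. We may assume $\|v\|\le c_0\eps^2\|u\|$ with $c_0$ small. Then $\|u^\perp\|$ is a small multiple of $\|u\|$. As $k\cdot p$ has mean zero, the equation for $u$ gives
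\[
(|\zeta|+|k|)\|u\|\lesssim\|(\zeta-\tfrac i2k\cdot p)u\|\lesssim\|v\|+\eps^2\|u^\perp\|\lesssim\eps\gamma .
\]
Thus $|k|^2\|u\|\lesssim\eps^2\|v\|$ and $|k|\|u^\perp\|\lesssim\|v\|$. Averaging the equation gives $|\zeta\br u|\lesssim\|v\|+|k|\|u^\perp\|\lesssim\|v\|$. This proves \eqref{Rbd}.

Let $\sR_0$ be the value of $\sR$ at $\tau=0$. It is multiplication by a function of size $\lesssim(\eps^2+|\zeta-\frac i2k\cdot p|)^{-1}$, and
\begin{equation}\label{R0}
\sR=(1+\tau\sR(\Gamma-\sC))\sR_0=\sR_0(1+\tau(\Gamma-\sC)\sR).
\end{equation}
If $|k|+|\zeta|\ge\eps^2$, the first identity, \eqref{Rbd} and \eqref{sublevel} give
\[
\|\sR b\|\lesssim\eps^{-2}\big(\eps^2/(|k|+|\zeta|)\big)^{1/4}\|b\|_{L^\infty}.
\]
Use this bound when $|k|+|\zeta|\ge\eps^2$, and \eqref{Rbd} otherwise. Since $\eta\le2\eps^2$, part (a) follows.

(b) The operator $\Gamma-\sC$ maps $L^2$ to $L^\infty$. So the second identity in \eqref{R0} gives $\|\sR b\|_{L^1}\lesssim(\|\sR_01\|_{L^1}+|\zeta|^{-1})\|b\|_{L^\infty}$, and the integral over $E_j$ is $\prec\|b\|_{L^\infty}$. The $L^2$ bound is Plancherel's theorem: by \eqref{coer}, $\sR$ is the Fourier transform of a semigroup which decays at a rate $\gtrsim\eta$.

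(c) By orthogonality we may work at one frequency $k$. Let $r\in\cM_k$ and $f=\hat fe^{ik\cdot x}$, and write $b_k=b(\cdot-k/2)$. The symbol of $fW$ is $\hat fW_k$. On the sphere,
\[
W_k=\sR^{-1}1+v,\qquad v=\tfrac i2k\cdot p+W_k-W=\tfrac i2k\cdot p+O(\sigma|k|).
\]
Put $y=\sR(r+\hat fv)$ and $\gamma=\eta^{-1/2}\|r\|+\eps^{-1}|k||\hat f|$. Then
\[
K\br{(r,f)}=\Pi[y\mu]+\hat f(N-N_k),\qquad N-N_k\prec|k| .
\]
Since $k\cdot p$ has mean zero, \eqref{coer} gives $\eta^{1/2}\|y\|+\eps\|y^\perp\|\lesssim\gamma$. The equation for $y$ and $|\zeta|\le\eta$ then give $\|(k\cdot p)y\|\lesssim\eps\gamma$. Hence $|k||\br y|\lesssim(\eps+|k|/\eps)\gamma$. If $|k|\le\eps^2$, take $\varphi=\br ye^{ik\cdot x}$. Then $K\br{(r,f)}-\varphi N$ equals $\Pi[y^\perp\mu]+(\hat f+\br y)(N-N_k)$, and the three required bounds follow. If $|k|>\eps^2$, then $\eps\|y\|\lesssim\gamma$ and we take $\varphi=0$.

Finally, $K\br{(0,e^{-ik\cdot x}),(0,e^{ik\cdot x})}$ is $|\Lambda|(2\pi P)^{-d}$ times
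\[
\int W_k\sR W_k\dd\mu-\int W\dd\mu=2\int v\dd\mu+\int v\sR v\dd\mu .
\]
The first term is $O(\sigma|k|^2)$, because $\int W_k\dd\mu$ is even in $k$. The second is $O(\eps^{-2}|k|^2)$, by the bound on $y$ with $r=0$ and $\hat f=1$.
\end{proof}

\begin{lemma}\label{stability}
Let $b$ be admissible, $|k|\le2\eps^{4/3}$ and $|E-E_0|\le\omega$. Let $\beta'_s$ be the restriction of $\cB_{s,k}b$ to the sphere $e=E$, moved to the sphere $e=E_0$ by dilation. Then $\|\beta_s-\beta'_s\|\prec\eps^{1/6}+P^{-n}$, uniformly in $s\ge0$.
\end{lemma}
\begin{proof}
The initial data differ by $\prec\omega+P^{-n}$. The generators differ by $O(\omega)\,ik\cdot p+\eps^2\sC'$, where $\sC'$ is self-adjoint, kills constants, and has norm $\lesssim\omega+P^{-n}$. Let $u_s$ be an orbit of either semigroup, or of its adjoint, with $\|u_0\|=1$. Then
\[
\int_0^\infty\|u_s^\perp\|^2\dd s\lesssim\eps^{-2},\qquad|k|^2\int_0^\infty\|u_s\|^2\dd s\lesssim\eps^{-2}|k|^2+\eps^2\quad(k\ne0).
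\]
The first bound is the energy identity. The second follows from \eqref{Rbd}, Lemma \ref{kato} with $X=1$ and $\eta_0\to0$, and Plancherel's theorem. Also $|\br{u',(k\cdot p)u}|\lesssim|k|(\|u'\|\|u^\perp\|+\|u'^\perp\|\|u\|)$. Duhamel's formula and Cauchy--Schwarz bound the difference of the semigroups by $O(\omega|k|\eps^{-2}+\omega+P^{-n})$, which is enough.
\end{proof}

\section{The start of the flow}\label{appI}

\begin{proof}[Proof of Lemma \ref{initial}]
At $\tau=0$, $G$ is the multiplier $M=(e-z-\eps^2\Sigma)^{-1}$. We have $|M|\lesssim(|e-E|+\eps^2)^{-1}$ and $\partial^jM\prec\eps^{-2j}|M|$. Thus $\int|M|\dd p+\int_I|M|\dd E\prec1$ and $\int|M|^2\dd p\prec\eps^{-2}$. Sums over $\Lambda^*$ may be replaced by integrals, with error $\prec\eps^{-C}/L$. The matrix elements of $T$ on $\cM_k$ are
\begin{equation}\label{elements}
\int\varphi(p)\overline{M_1(p_+)}M_2(p_-)\dd p ,
\end{equation}
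where $\varphi$ and its derivatives are $\prec1$. For $\widetilde T$ there is no conjugation. The bounds on $\|G\|_\infty$ and $\int\|TA\|_2\dd E_1$ are now immediate.

Let $p_0$ be the radial projection of $p$ to the sphere $e=E_0$. An entry of $\Xi$ has the form $\int\varphi\,(M-(e-E_0-i0)^{-1})$. After a smooth cutoff, the part away from the sphere is $\prec\omega$. Near the sphere, replacing $\Sigma(p)$ by $\Sigma(p_0)$ costs $\prec\eps^2\int|e-E_0||M|^2\prec\omega$. The radial integral is then the Cauchy transform of a smooth function, evaluated in the upper half plane within $O(\omega)$ of $E_0$. This transform is Lipschitz up to the boundary, so $\|\Xi\|_\infty\prec\omega$.

Next we have
\begin{equation}\label{two}
\int|M_1(p+k)||M_2(p)|\dd p\prec\eps^{-1}|k|^{-1/2}.
\end{equation}
Indeed, the region where one factor is $O(1)$ contributes $\prec1$. Elsewhere $e(p+k)=e(p)+k\cdot p+|k|^2/2$, and we apply \eqref{sublevel} on each sphere. For $|k|\ge\eps^{4/3}$, \eqref{two} is $\prec\eps^{-5/3}$. By Plancherel's theorem and $d\ge2$,
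\[
\|G\one_x\|_4^4\prec\int(|M|*|M|)^2\prec\eps^{-5/3}+\eps^{-4}\eps^{4d/3}\lesssim\eps^{-5/3}.
\]

For $|k|\ge\eps^{4/3}$, the operators $T,\widetilde T,K$ have norm $\prec\eps^{-2+1/6}$ on $\cM_k$, by \eqref{two} and Lemma \ref{ladder}(a). Let $|k|\le\eps^{4/3}$. The region $|e-E_0|\ge4\omega$ contributes $\prec1/\omega$ to \eqref{elements}. On the rest, evaluate $\varphi$, $\Sigma$ and the Jacobian of polar coordinates at $p_0$, and replace $e(p_\pm)$ by $e(p)\pm k\cdot p_0/2$. The denominators change by $O(\eps^{13/6})$, so the error is $\prec\eps^{-2+1/6}$. Extend the integral over $e(p)$ to $\R$, which again costs $\prec1/\omega$. By residues the result is $0$ for $\widetilde T$, and for $T$ it is
\[
\int\varphi(p)\big(\zeta+\eps^2\Gamma(p)-\tfrac i2k\cdot p\big)^{-1}\dd\mu(p).
\]
This is the matrix element of $K$.

Finally let $|\zeta|\le\eta$, so that $W\prec\eps^2$. Put $X(k)=e^{-ik\cdot x}(T-K)e^{ik\cdot x}$ on $\cM_0$. In terms of symbols, it remains to show that
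\[
(X(k)-X(0))W\prec\eps^{1/18-2}|k|,\qquad|\Lambda|^{-1}W\cdot(X(k)-X(0))W\prec\eps^{1/18-2}|k|^2 .
\]
For $|k|\ge\eps^2$ these follow from $\|X(k)\|\prec\eps^{-2+1/6}$. The formulas for $X(k)$ make sense for all real $|k|\le2\eps^2$. There they satisfy the same bound, and $\|\partial^3X\|\prec\eps^{-8}$. Interpolation of derivatives gives $\|\partial^jX\|\prec\eps^{-2-2j+1/18}$ for $j=1,2$ and $|k|\le\eps^2$. This proves the first estimate. For the second, $W\cdot X(k)W$ is even in $k\in\Lambda^*$ by symmetry of $T-K$, so the left side is a second difference.
\end{proof}

\section{Reduction to the finite model}

\begin{proof}[Proof of Proposition \ref{reduce}]
\emph{From $\R^d$ to a torus.} We use the fibration by total momentum; see \cite{DS} for its use with stationary potentials. On the symmetric Fock space over $L^2(\R^d)$, let $\Omega$ be the vacuum, $\Phi(g)=a(g)+a^*(g)$ the field operator, and $\mathbf P$ the second quantization of multiplication by $q$. In the vacuum, the commuting operators $e^{-ix\cdot\mathbf P}\Phi(\hR^{1/2})e^{ix\cdot\mathbf P}$ have the law of $V(x)$. Conjugating by $e^{ix\cdot\mathbf P}$ gives
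\[
\cE_{t,k}b(p)=\br{e^{-itH_{p_+}}\Omega,\;b(p-\mathbf P)e^{-itH_{p_-}}\Omega},\qquad H_p=\tfrac12|p-\mathbf P|^2+\eps\Phi(\hR^{1/2}).
\]
Cauchy--Schwarz gives \eqref{CS}. The same formula describes the equation on $(\R/L\Z)^d$ with periodized covariance, once $q$ is rounded to $(2\pi/L)\Z^d$ in both $\mathbf P$ and $\hR$.

Let $\mathbf N$ be $1$ plus the second quantization of $\br q$. It commutes with $\mathbf P$, and $\|[\mathbf N^2,\Phi(\hR^{1/2})]v\|\lesssim\|\mathbf N^{3/2}v\|$. The Dyson series shows that $y=\|\mathbf N^2e^{-itH_p}\Omega\|$ is finite. It satisfies $y'\lesssim y^{3/4}$, so $y\lesssim\br t^4$. With Duhamel's formula this gives continuity in $(k,p)$. Rounding $p,k,q$ changes $\hR^{1/2}$ by $O(L^{-1/2})$ in $L^2$. It therefore changes $H_{p_\pm}v$ and $b(p-\mathbf P)v$ by $\prec L^{-1/2}\|\mathbf N^2v\|$. By Duhamel's formula, $\cE_{t,k}b(p)$ changes by $\prec\br t^5L^{-1/2}\le\eps$.

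\emph{From the torus to $\Lambda$.} In case (i) let $\varpi(s)=j\log(1+s)$ with $j\nu>\kappa+3$. In case (ii) let $\varpi(s)=s^\alpha/4$. This weight is subadditive, and
\[
\hR(q)^{1/2}\lesssim\br q^{-d-2}e^{-\varpi(|q|)},\qquad t\xi\le\eps,\quad\text{where }\xi=e^{-\varpi(P/2)} .
\]
Let $V^{(n)}$ be the part of $V$ with frequencies in the unit cube at $n\in\Z^d$. By Bernstein's inequality, its supremum is controlled by $O(L^d)$ point values. Gaussian tails give $\|V^{(n)}\|_{L^\infty}\lesssim P\br n^{-d-1}e^{-\varpi(|n|)}$ for all $n$, with overwhelming probability. Put $\Theta=\exp\varpi(\min(|D|,P/2))$. The Schur test over unit cubes gives $\|\Theta V\Theta^{-1}\|\prec1$.

Let $v$ be a normalized plane wave of energy $E=O(1)$, and let $\mathsf P$ be the spectral projection of $H$ onto $(-\infty,E+1]$. Then $\|v-\mathsf Pv\|\prec\eps$. The identity
\[
-\tfrac12\Delta\,\Theta\mathsf P=\Theta\mathsf P\,H\mathsf P-\eps(\Theta V\Theta^{-1})\Theta\mathsf P
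\]
gives $\|\Delta\Theta\mathsf P\|\lesssim\|\Theta\mathsf P\|$. So frequencies above a large constant carry at most half of the norm of $\Theta\mathsf P$, and hence $\|\Theta\mathsf P\|\lesssim1$. Thus $\psi_s=e^{-isH}\mathsf Pv$ satisfies $\|\Theta\psi_s\|+\|\Theta V\psi_s\|\prec1$ for all $s$.

Let $\psi'_s$ be the part of $\psi_s$ with $|D|\le P/2$, and let $V'=\sum_{|n|\le P}V^{(n)}$. Then $\|\psi_s-\psi'_s\|+\|V-V'\|_{L^\infty}\prec\xi$ and
\[
\|(i\partial_s+\tfrac12\Delta-\eps V')\psi'_s\|\prec\xi .
\]
Every term here has frequencies at most $2P$, and on such functions restriction to $\Lambda$ is an isometry up to normalization. So $\psi'_s|_\Lambda$ solves the equation of the finite model with error $\prec\xi$. At time $t$, both evolutions of $v$ are therefore within $\prec\eps$ of $\psi'_t$. The two versions of $\Op_k(b)$ agree on $\psi'_t$. Applying this to the plane waves $p'\pm k'/2$ finishes the proof.
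\end{proof}

\end{document}
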